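\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\C}{C}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}

\title[CAT(0) mapping tori]{CAT(0) mapping tori of polynomially growing automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A free-by-cyclic group need not be CAT(0). We determine which polynomially growing automorphisms of finitely generated free groups have CAT(0) mapping tori.

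The mapping torus is CAT(0) if and only if its abelian subgroups carry compatible Euclidean metrics. This condition reduces to a finite system of linear equations and inequalities, and it involves only the linearly growing part of the automorphism.

Along the way we show that a group with a virtually abelian hierarchy is CAT(0) as soon as it acts properly, by semisimple isometries, on a proper CAT(0) space.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
A group is \emph{CAT(0)} if it acts properly and cocompactly by isometries on a complete CAT(0) space. It is \emph{free-by-cyclic} if it is the mapping torus $F\rtimes_\varphi\Z$ of an automorphism $\varphi$ of a free group $F$ of finite rank. The automorphism $\varphi$ is \emph{polynomially growing} if, for each $x\in F$, the cyclically reduced length of $\varphi^n(x)$ is bounded by a polynomial in $n$.

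The problem of recognizing the CAT(0) groups among free-by-cyclic groups goes back to Gersten \cite{Ger}, who showed that the mapping torus of
\begin{equation}\label{eq:Gersten}
a\mapsto a,\quad b\mapsto ba,\quad c\mapsto ca^2
\end{equation}
is not CAT(0). Brady \cite{Bra} proved that there are no such examples in rank $2$, and Hagen and Wise \cite{HW} proved that every hyperbolic free-by-cyclic group is CAT(0). For polynomially growing automorphisms, families of CAT(0) mapping tori were constructed by Samuelson \cite{Sam} and Lyman \cite{Lym}. Recently Delage \cite{Del} found new examples and new non-examples in rank $3$, the latter contradicting \cite[Theorem~4.4]{Sam}. He observed that all known obstructions come from linear growth, and asked when a polynomially growing automorphism has a CAT(0) mapping torus. We answer this question in every rank and for every degree of growth.

\subsection{The criterion}
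In \cite{MM} Merladet Urig\"uen and Minasyan studied finite graphs of finitely generated virtually abelian groups by means of an auxiliary action of the fundamental group on a Euclidean space. Such an action puts compatible Euclidean metrics on the vertex groups. Its invariant subspaces can then be glued together into a cocompact CAT(0) space, see \cite[Proposition~1.9]{MM}. We adapt both halves of this idea to mapping tori. The appropriate notion of compatibility is the following.

\begin{defn}\label{def:Eucl}
A \emph{Euclidean structure} on a free-by-cyclic group $G$ is a function $Q\colon G\to\R$ such that
\begin{itemize}
\item[(E1)] $Q$ is constant on conjugacy classes;
\item[(E2)] the restriction of $Q$ to any abelian subgroup $A$ extends to a positive definite quadratic form on $A\otimes\R$;
\item[(E3)] for each $z\in G$, the map $x\mapsto Q(xz)-Q(x)-Q(z)$ is a homomorphism from the centralizer $\C_G(z)$ to $\R$.
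\end{itemize}
\end{defn}

In Section~\ref{sec:towers} we describe a finite index subgroup of the mapping torus by a \emph{tower of annuli}. Each tower comes with a finite system \eqref{eq:system} of linear equations and strict inequalities, with integer coefficients.

\begin{thm}\label{thm:main}
Let $G=F\rtimes_\varphi\Z$, where $\varphi$ is polynomially growing. Then the following are equivalent:
\begin{itemize}
\item[(i)] $G$ is CAT(0);
\item[(ii)] $G$ acts properly by semisimple isometries on a complete CAT(0) space;
\item[(iii)] $G$ has a Euclidean structure;
\item[(iv)] for some (equivalently, every) tower for $G$, the system \eqref{eq:system} has a solution;
\item[(v)] every free-by-cyclic subgroup of $G$ whose monodromy grows at most linearly is CAT(0).
\end{itemize}
\end{thm}

Thus growth of degree $2$ or higher creates no obstructions of its own.

\begin{ex}\label{ex:high}
Let $F$ be free on $x_1,\dots,x_n$ and let
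\[\varphi(x_1)=x_1,\quad \varphi(x_2)=x_2x_1,\quad \varphi(x_i)=x_iw_i~\text{ for } 3\le i\le n,\]
where $w_i$ is any word in $x_1,\dots,x_{i-1}$ with non-zero exponent sum in $x_{i-1}$. Then $F\rtimes_\varphi\Z$ is CAT(0); see Example~\ref{ex:base}.
\end{ex}

\subsection{Cocompact cores}
To pass from a finite index subgroup back to $G$, we extend the gluing construction of \cite[Section~11]{MM}. The Euclidean space is replaced by an arbitrary proper CAT(0) space, and the single splitting is replaced by a hierarchy.

\begin{notation}\label{not:H}
We write $\mathfrak H$ for the smallest class of groups that contains all finitely generated virtually abelian groups and is closed under forming fundamental groups of finite graphs of groups with finitely generated virtually abelian edge groups.
\end{notation}

\begin{thm}\label{thm:core}
If a group $G\in\mathfrak H$ acts properly by semisimple isometries on a proper CAT(0) space, then $G$ is CAT(0). In particular, $G$ is CAT(0) if it embeds in a CAT(0) group or has a CAT(0) subgroup of finite index.
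\end{thm}

\subsection{Applications and methods}
Recall that a group has property \emph{(VRC)} if each of its cyclic subgroups is a retract of a finite index subgroup. The last part of the next statement is the analogue of \cite[Proposition~1.9]{MM} for mapping tori.

\begin{cor}\label{cor:apps}
Let $G=F\rtimes_\varphi\Z$, where $\varphi$ is polynomially growing.
\begin{itemize}
\item[(a)] If $F\rtimes_{\varphi^n}\Z$ is CAT(0) for some $n\ge1$, then so is $G$.
\item[(b)] If $G$ is CAT(0), then so is every finitely generated subgroup of $G$.
\item[(c)] If $G$ has (VRC), then $G$ is CAT(0).
\end{itemize}
\end{cor}

The system \eqref{eq:system} is a counterpart of the equations of Buyalo and Kobel'skii for non-positively curved graph manifolds (see \cite{BS}), and its necessity follows from the arguments of Gersten \cite{Ger} and of Kapovich and Leeb \cite{KL}. Our work lies in proving sufficiency. The strata of higher degree impose equalities between translation lengths, and to satisfy them we must shorten certain closed geodesics without changing any flats. We do this in Section~\ref{sec:funnels} by attaching narrowing annuli along geodesics that make an angle greater than $\pi$ at some point.

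The use of such excess angles, and their creation by means of comparison triangles, come from Brown's work \cite{Bro} on negatively curved $2$-complexes. Our complexes have dimension $3$ and contain products. In Section~\ref{sec:suff} we find the required excess at the points where a geodesic passes between two products with different fibres.

\section{Background}
Our reference for CAT(0) geometry is \cite{BH}. A space is \emph{non-positively curved} if it is locally CAT(0).

\subsection{Translation lengths}
\begin{lemma}\label{lem:lengths}
Let a group $G$ act by semisimple isometries on a complete CAT(0) space, and let $Q(g)$ be the square of the translation length of $g\in G$. For each $z\in G$ with $Q(z)>0$ there is a homomorphism $h_z\colon\C_G(z)\to\R$ with the following property. If $A\leqslant G$ is free abelian of finite rank, contains $z$ and acts properly, then $Q|_A$ is a positive definite quadratic form, and the associated inner product satisfies $\langle x,z\rangle=h_z(x)$ for all $x\in A$.
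\end{lemma}

\begin{proof}
By \cite[Theorem~II.6.8]{BH}, $\C_G(z)$ preserves the splitting $\Min(z)=Y\times\R$ and acts on $\R$ by translations. Let $h_z(x)$ be the product of the signed translations of $x$ and $z$ on $\R$. By the Flat Torus Theorem \cite[Theorem~II.7.1]{BH}, $A$ acts as a lattice of translations on a flat contained in $\Min(z)$. On this flat the $\R$-coordinate is the orthogonal projection to an axis of $z$, which gives the formula.
\end{proof}

\subsection{Piecewise Euclidean complexes}
By a \emph{complex} we mean a finite, possibly disconnected, piecewise Euclidean polyhedral complex. We subdivide complexes without comment. The link $\Lk(p)$ of a point $p$ carries its intrinsic metric, which is not truncated at $\pi$ and equals $\infty$ between different components.

A complex is non-positively curved if and only if the links of its vertices are CAT(1) \cite[Theorem~II.5.2]{BH}. A compact locally CAT(1) length space is CAT(1) if and only if it contains no isometrically embedded circle of length less than $2\pi$ \cite[Proposition~II.4.16]{BH}.

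A polygonal path passing through $p$ makes a \emph{turn} there, namely the pair of points of $\Lk(p)$ given by its backward and forward directions. The \emph{angle} of the turn is the distance between these points. The path is a local geodesic if and only if all its angles are at least $\pi$. Locally geodesic loops are called \emph{closed geodesics}.

\begin{defn}
A turn is \emph{strict} if its angle is greater than $\pi$. A closed geodesic is \emph{strict} if it makes a strict turn, and \emph{plain} otherwise.
\end{defn}

For instance, every closed geodesic in a graph is strict. If $Y$ is a complex without isolated points, then the circles $\{y\}\times S^1$ in $Y\times S^1$ are plain.

\subsection{Polynomially growing automorphisms}
We use two known facts about a polynomially growing automorphism $\varphi$ of $F$.

\begin{thm}[{\cite[Corollary~5.7.6]{BFH1}, \cite[Theorem~1.1]{BFH2}}]\label{thm:BFH}
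Some positive power of the outer class of $\varphi$ is represented by a homotopy equivalence $f$ of a finite connected graph, with edges $E_1,\dots,E_n$, such that $f$ fixes every vertex and $f(E_i)=v_iE_iu_i$, where $u_i$ and $v_i$ are possibly trivial loops crossing only the edges $E_1,\dots,E_{i-1}$.
\end{thm}

\begin{thm}[{see \cite[Theorem~3.2]{Mut}}]\label{thm:hier}
The group $F\rtimes_\varphi\Z$ can be built from infinite cyclic groups by repeatedly forming finite graphs of groups with cyclic edge groups. In particular, it belongs to $\mathfrak H$.
\end{thm}

The second fact comes from the relative train track maps of \cite{BeH}. The top stratum of such a map gives a $\varphi$-invariant free splitting of $F$, and hence a cyclic splitting of the mapping torus. Its vertex groups are mapping tori of polynomially growing automorphisms in smaller rank.

\section{Cocompact cores for virtually abelian hierarchies}\label{sec:core}
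In this section we prove Theorem~\ref{thm:core}. An edge group of the hierarchy need not be elliptic in the splittings below it, so the induction requires a stronger statement.

\begin{prop}\label{prop:core}
Let $G\in\mathfrak H$ act properly by semisimple isometries on a proper CAT(0) space $W$, and let $K\subseteq W$ be compact. Then $G$ acts properly and cocompactly on a proper CAT(0) space $X$, and there are $G$-equivariant maps $s\colon GK\to X$ and $p\colon X\to W$ such that
\begin{itemize}
\item $p$ is $1$-Lipschitz and $p\circ s$ is the inclusion of $GK$ in $W$;
\item $s$ is an isometric embedding on each convex subset of $W$ contained in $GK$.
\end{itemize}
\end{prop}

\begin{proof}
After enlarging $K$, we may assume that it is a closed ball. We argue by induction on the number of steps needed to build $G$ in Notation~\ref{not:H}.

If $G$ is virtually abelian, then it acts cocompactly on a flat in $W$, by \cite[Corollary~II.7.2]{BH}. Let $X$ be a closed metric neighbourhood of this flat containing $K$. It is convex, and it is $G$-cocompact because $W$ is proper. We take $s$ and $p$ to be the inclusions.

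Now suppose that $G$ splits as in Notation~\ref{not:H} and that the statement holds for the vertex groups. Let $T$ be the Bass--Serre tree and fix a vertex $o\in T$. For $z\in GK$, let $T_z$ be the subtree spanned by $\{go\mid z\in gK\}$, so that $T_{gz}=gT_z$. Only finitely many translates of $K$ meet $K$. Hence there is a finite subtree $T_K$ containing $T_z$ for all $z\in K$. For each vertex or edge $x$ of $T$, set
\[Z_x=\bigcup\{gK\mid g\in G,~x\in gT_K\}.\]
The elements $g$ in this union form finitely many right cosets of the stabilizer $G_x$, so $Z_x$ is the $G_x$-orbit of a compact set. Moreover,
\begin{equation}\label{eq:Tz}
z\in Z_x~\text{ whenever }x\in T_z .
\end{equation}

By the virtually abelian case, for each edge $e$ there is a closed convex $G_e$-cocompact set $C_e\subseteq W$ containing $Z_e$. We choose these sets so that $C_{ge}=gC_e$. For a vertex $v$, let $Z_v'$ be the union of $Z_v$ with the sets $C_e$, over all edges $e$ at $v$. This is again the $G_v$-orbit of a compact set. The induction hypothesis provides a space $X_v$ and maps $s_v\colon Z'_v\to X_v$ and $p_v\colon X_v\to W$. We choose them for one vertex in each $G$-orbit and transport them by $G$.

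Let $X$ be obtained from $\bigsqcup_v X_v$ by identifying $s_u(z)$ with $s_v(z)$, for every edge $e=[u,v]$ and all $z\in C_e$. Each of these identifications is an isometry between complete convex subsets. By \cite[Theorem~II.11.1]{BH}, the space built in this way over a finite subtree of $T$ is CAT(0) and embeds isometrically in the space built over any larger finite subtree. Therefore $X$ is CAT(0), and $G$ acts on it cocompactly.

The maps $p_v$ combine to an equivariant $1$-Lipschitz map $p\colon X\to W$. It follows that a bounded subset of $X$ meets only finitely many translates of any compact set. So the action on $X$ is proper, and $X$ is a proper space.

Define $s(z)=s_v(z)$, where $v$ is any vertex of $T_z$. By \eqref{eq:Tz} and the connectedness of $T_z$, this does not depend on $v$. The map $s$ is equivariant and $p(s(z))=z$. On the convex set $gK$ it agrees with $s_{go}$, so it is isometric there. A geodesic segment contained in $GK$ is a finite union of subsegments lying in translates of $K$, and thus $s$ preserves its length. Since $p$ is $1$-Lipschitz, $s$ also preserves the distance between its endpoints.
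\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
The first claim is contained in Proposition~\ref{prop:core}. A CAT(0) space with a proper cocompact action is proper, and such an action is semisimple \cite[I.8.4 and II.6.10]{BH}. This deals with subgroups of CAT(0) groups.

Suppose that a finite index subgroup $H\leqslant G$, which we may take to be normal, acts properly and cocompactly on a CAT(0) space $Y$. The induced action of $G$ on $Y^{|G:H|}$ is proper, and $H$ acts by semisimple isometries on each factor. An isometry with a semisimple non-zero power is semisimple \cite[II.6.7 and II.6.8]{BH}, so the first claim applies.
\end{proof}

\section{Towers of annuli}\label{sec:towers}
Here we separate the linear part of a mapping torus from the rest. Decompositions of this kind are well known (see \cite{Mac,AM}); we derive the precise form that we need from Theorem~\ref{thm:BFH}.

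\begin{defn}\label{def:block}
A \emph{block system} is a finite bipartite graph of groups, not necessarily connected. Its vertices are called \emph{blocks} and \emph{flats}, and they satisfy the following conditions.
\begin{itemize}
\item[(B1)] The group of a block $v$ is $B_v=F_v\times\langle t_v\rangle$, where $F_v$ is free of finite rank (possibly trivial) and $\langle t_v\rangle\cong\Z$. We call $t_v$ the \emph{fibre} of $v$.
\item[(B2)] Each flat is a group $A\cong\Z^2$ with a basis $r_A,s_A$, and is incident to at least one edge.
\item[(B3)] The group of an edge $e$ joining $A$ to $v$ is $A$. Its embedding in $B_v$ sends $r_A$ to an element $r_e\in F_v$ that is not a proper power, and sends $r_A^{k_e}s_A$ to $t_v$, for some $k_e\in\Z$.
\item[(B4)] If $e\ne e'$ are incident to the same flat, then $k_e\ne k_{e'}$. If they are incident to the same block $v$, then $r_e$ is not conjugate to $r_{e'}^{\pm1}$ in $F_v$.
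\end{itemize}
The associated \emph{block space} is the graph of spaces in which flats are tori and each block is the product of a finite graph with a circle. A loop in a space containing the block space is \emph{transverse} if it is not freely homotopic, in that space, to a loop in a block.
\end{defn}

\begin{defn}\label{def:tower}
A \emph{tower} is a sequence of spaces $X_0\subset\dots\subset X_m$ together with a class $\chi\in H^1(X_m;\Z)$, such that
\begin{itemize}
\item $X_0$ is a block space, with $\chi(F_v)=0$ and $\chi(t_v)=1$ for every block $v$;
\item $X_j$ is obtained from $X_{j-1}$ by attaching an annulus that joins a loop $g_j$, transverse in $X_{j-1}$, to the fibre $t_{v_j}$ of some block.
\end{itemize}
It is a \emph{tower for} a group $G$ if $X_m$ is connected and $\pi_1(X_m)$ is isomorphic to a finite index subgroup of $G$.
\end{defn}

Since $\chi(g_j)=\chi(t_{v_j})=1$, each annulus is attached along loops of infinite order. Hence blocks, flats and the components of all $X_j$ are $\pi_1$-injective in $X_m$.

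The system of a tower has the following unknowns: a real polynomial $q_A(k)=\alpha_Ak^2+2\beta_Ak+c_A$ for each flat $A$, and a homomorphism $h_v\colon B_v\to\R$ for each block $v$. For every edge $e$, joining $A$ to $v$, we require
\begin{equation}\label{eq:system}
\alpha_A>0,\qquad q_A(k_e)=h_v(t_v),\qquad \alpha_Ak_e+\beta_A=h_v(r_e).
\end{equation}
Note that this system depends only on $X_0$.

\begin{rem}\label{rem:forms}
Give $A\otimes\R$ the quadratic form $r_A^xs_A^y\mapsto\alpha_Ax^2+2\beta_Axy+c_Ay^2$, and identify $A$ with its image in $B_v$. The two equations in \eqref{eq:system} then say that
\[\langle x,t_v\rangle=h_v(x)\quad\text{for all }x\in A.\]
Adding one constant to all $c_A$ and all $h_v(t_v)$ takes solutions to solutions. So if there is a solution, then there is one in which all these forms are positive definite and all $h_v(t_v)$ are positive.
\end{rem}

\begin{lemma}\label{lem:add}
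Let $X'$ be obtained from the top space $X_m$ of a tower by attaching an annulus joining two loops $a$ and $b$, and let $\chi'\in H^1(X';\Z)$ extend $\chi$. If $\chi(a)=\chi(b)=1$, then $X'$ is homotopy equivalent to the top space of a tower whose class corresponds to $\chi'$.
\end{lemma}

\begin{proof}
We first enlarge the tower, without changing the homotopy type of its top space, so that $a$ becomes freely homotopic to a fibre.

If $a$ is transverse in $X_m$, we add to $X_0$ an isolated block with trivial free factor, and we add a last annulus joining $a$ to its fibre.

Otherwise we may assume that $a=ut_v$, where $u\in F_v$. If $u=1$, there is nothing to do. If not, write $u$ as a power of an element $r$ that is not a proper power. Unless $r^{\pm1}$ is conjugate in $F_v$ to some $r_e$, add the flat $\langle r,t_v\rangle$ and join it to $v$. Now $a$ is freely homotopic to $r_A^ks_A$, for some flat $A$ and some $k\in\Z$. If $k$ differs from $k_e$ for all edges $e$ at $A$, add a block with group $A$ and fibre $r_A^ks_A$, and join it to $A$. This block can be homotoped into $v$, so the loops $g_j$ remain transverse.

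We do the same for $b$. We may then assume that $a=t_u$ and $b=t_v$ are fibres, and attach the new annulus to $X_0$. Let $X_j'$ be the union of $X_j$ with this annulus. The blocks $u$ and $v$ merge into a single block, with group $(F_u*F_v)\times\Z$ if $u\ne v$ and $(F_u*\Z)\times\Z$ if $u=v$. We take its free factor to be the kernel of $\chi'$. Conditions (B3) and (B4) persist, so $X_0'$ is a block space.

It remains to check that $g_j$ is transverse in $X'_{j-1}$. Suppose that it is freely homotopic there to a loop $x$ in a block, and consider the splitting along the new annulus. The element $g_j$ is elliptic in this splitting. The old block groups inject in the fundamental groups of the components of $X_{j-1}$, so a word that is cyclically reduced for the splitting of the merged block is also cyclically reduced for the splitting of $X'_{j-1}$. As $x$ is elliptic, it can therefore be taken to lie in an old block.

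Now $g_j$ and $x$ are loops in $X_{j-1}$ that become freely homotopic in $X'_{j-1}$. By Bass--Serre theory, $g_j$ is freely homotopic in $X_{j-1}$ either to $x$ or to a power of $t_u$ or $t_v$. Both cases contradict its transversality.
\end{proof}

\begin{prop}\label{prop:tower}
If $\varphi$ is polynomially growing, then for some $k\ge1$ there is a tower with $\pi_1(X_m)\cong F\rtimes_{\varphi^k}\Z$, in which $\chi$ is the projection to $\Z$.
\end{prop}

\begin{proof}
Let $f$ be the map from Theorem~\ref{thm:BFH}. Let $M_i$ be the mapping torus of its restriction to the union of all vertices with $E_1,\dots,E_i$, and let $\chi$ be the class given by the projection to the circle. Then $M_0$ is a disjoint union of circles, so it is a block space. The space $M_i$ is obtained from $M_{i-1}$ by adding the edge $E_i$ and a $2$-cell with relation
\[E_i^{-1}(v_i^{-1}t)E_i=u_it',\]
where $t$ and $t'$ are the circles at the endpoints of $E_i$. This amounts to attaching an annulus along two loops on which $\chi=1$. The statement follows from Lemma~\ref{lem:add} by induction.
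\end{proof}

\section{Shortening strict geodesics}\label{sec:funnels}
In this section we show that finitely many strict closed geodesics can be shortened independently, and by arbitrary amounts, while the plain ones are left alone. It is convenient to leave the class of complexes temporarily.

\begin{defn}
A \emph{collar} is a compact annulus with a smooth Riemannian metric, consisting of two parts. The first is a warped product $[0,w]\times\R/\Z$ with metric $du^2+f(u)^2d\vartheta^2$, where $f$ is convex and equals $\ell\cosh(\kappa u)$ near $0$, for some $\ell,\kappa>0$. The second is a flat annulus bounded by the circle $u=w$ and a polygonal curve. We call $w$ the \emph{width} of the collar, and the circle $u=0$ its \emph{rim}.

A \emph{collared complex} is a compact space obtained by attaching finitely many disjoint collars to a complex along boundary curves, so that the result is a surface, possibly with boundary, near each collar.
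\end{defn}

A collar has non-positive curvature, which is negative near the rim, and the rim is a closed geodesic of length $\ell$. The function $u$ is convex along geodesics. Hence a geodesic that leaves the rim transversally reaches the circle $u=w$.

\begin{prop}\label{prop:funnel}
Let $\gamma_1,\dots,\gamma_n$ be strict closed geodesics in a non-positively curved complex $X$. Assume that no $\gamma_i$ represents a proper power, and that $\gamma_i$ is not freely homotopic to $\gamma_j^{\pm1}$ for $i\ne j$. Let $D>0$ and $0<\ell_i<|\gamma_i|$. Then, by adding $2$-dimensional pieces to $X$, one can obtain a non-positively curved collared complex $X^+$, with collars $U_1,\dots,U_n$ disjoint from $X$, such that
\begin{itemize}
\item[(a)] $X^+$ deformation retracts to $X$;
\item[(b)] $U_i$ has width greater than $D$, and its rim is a free boundary circle of length $\ell_i$, freely homotopic to $\gamma_i$;
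\item[(c)] every plain closed geodesic of $X$ is a plain closed geodesic of $X^+$.
\end{itemize}
\end{prop}

\begin{proof}
We may assume that $X$ is connected and simplicial, and that each $\gamma_i$ is an edge loop making a strict turn at some vertex. The lifts of the $\gamma_i$ to the universal cover $\widetilde X$ will be called \emph{lines}. By our assumptions, each line covers only one $\gamma_i$, and its stabilizer is generated by an element represented by $\gamma_i$. A \emph{segment} is a finite edge path in a line.

Each edge lies in finitely many lines, and distinct lines cannot share a ray, because they are periodic. So there is $N\ge3$ such that every segment with at least $N-1$ edges lies in just one line.

Choose $\mu\in(0,1]$ such that distinct edges at a vertex of $X$ are at distance at least $\mu$ in the link, and every strict turn between two edges has angle at least $\pi+\mu$. Set $\eta=\mu/10$. The number $\delta\in(0,\eta)$ will be taken sufficiently small in terms of all these data.

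\smallskip\noindent\emph{Step 1: the annuli.}
Fix $i$ and drop it from the notation. Draw a bi-infinite polygonal path in the plane whose edge lengths are those of $\gamma$, repeated periodically. Let it turn left by $\delta$ at the vertices where $\gamma$ makes a strict turn, and go straight on at the others. The shift by one period is a rotation through an angle $\Theta$, a fixed positive multiple of $\delta$, about a point $o$. As $\delta\to0$, one period of the path converges to a straight segment, and $o$ lies to its left at distance $(1+o(1))|\gamma|/\Theta$.

Coning one period to $o$ and identifying the two extreme radii, we get a flat cone of angle $\Theta$. Its boundary is a copy of $\gamma$, with interior angle $\pi-\delta$ at the vertices where $\gamma$ turns strictly and $\pi$ elsewhere.

Fix $\ell'\in(\ell,|\gamma|)$. The distance from the boundary to the circle of circumference $\ell'$ about $o$ tends to infinity as $\delta\to0$. Replace the disc bounded by this circle with a warped product of width $w>\max\{D,(\ell'-\ell)/\Theta\}$. For $f$ we take a smooth convex function that equals $\ell\cosh(\kappa u)$ near $0$ and $\ell'+\Theta(u-w)$ near $w$. Call the resulting annulus $A$. It contains a collar $U$ whose distance from the copy of $\gamma$ tends to infinity as $\delta\to0$.

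\smallskip\noindent\emph{Step 2: folding.}
Attach to each line $\lambda$ a copy $A_\lambda$ of the universal cover of the corresponding annulus. Two lines making the same strict turn would now violate the link condition, so we fold these copies together over their common segments.

Let $(p_j)_{j\in\Z}$ be the vertices of $\lambda$. In $A_\lambda$ draw two straight rays from each $p_j$: a ray $R_j^+$ at angle $\eta$ to $[p_j,p_{j+1}]$, and a ray $R_j^-$ at angle $\eta$ to $[p_j,p_{j-1}]$. For a segment $\sigma=[p_j,p_k]$ with $1\le k-j\le N$, let $a(\sigma)$ be the point where $R_j^+$ meets $R_k^-$. Let $\Delta(\sigma)$ be the polygon bounded by $\sigma$ and these two rays, and let $\theta(\sigma)$ be its angle at $a(\sigma)$.

In the limit $\delta=0$, the polygons $\Delta(\sigma)$ are isosceles triangles with $\theta(\sigma)=\pi-2\eta$, and the rays cut their union into cells $c(\sigma)$. If $\sigma$ is an edge, then $c(\sigma)=\Delta(\sigma)$. Otherwise $c(\sigma)$ is the quadrilateral whose vertices are $a(\sigma)$ and the three points $a(\sigma')$, where $\sigma'$ is obtained from $\sigma$ by deleting one or both of its end edges. Here $a(\sigma')=\sigma'$ if $\sigma'$ is a vertex.

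All the crossings are transverse, and there are finitely many of them modulo the group action. So for small $\delta$ the pattern of cells is the same, it is disjoint from the collars, and $\theta(\sigma)>\pi/2$.

The subdivided polygon $\Delta(\sigma)$ is determined by the edge lengths of $\sigma$ and by which of its turns are strict. In particular, it does not depend on $\lambda$. For each $\sigma$ with at most $N$ edges, identify the copies of $\Delta(\sigma)$ in all $A_\lambda$ with $\sigma\subset\lambda$. Thus a single cell $c(\sigma)$ remains for each $\sigma$. Let $X^+$ be the quotient of the resulting space by $\pi_1(X)$.

The part of each annulus outside the cells retracts onto their union. The cells can then be collapsed in order of decreasing length of $\sigma$, each from its vertex $a(\sigma)$. This proves (a), and (b) is clear.

\smallskip\noindent\emph{Step 3: the link at $a(\sigma)$.}
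Let $\sigma$ have at least one edge, and write $\theta=\theta(\sigma)$. If $\sigma$ has $N$ edges, then the space is a flat surface near $a(\sigma)$. Otherwise, the link is a graph with the following vertices:
\begin{itemize}
\item $x_0$ and $y_0$, corresponding to deleting the first and the last edge of $\sigma$, respectively;
\item a vertex $x_e$ for each segment $e\sigma$, and a vertex $y_{e'}$ for each segment $\sigma e'$, where $e$ and $e'$ are edges.
\end{itemize}
The cell $c(\sigma)$ gives an edge $x_0y_0$, and each cell $c(e\sigma e')$ gives an edge $x_ey_{e'}$. These edges have length $\theta$. The cells $c(e\sigma)$ and $c(\sigma e')$ give edges $x_ey_0$ and $x_0y_{e'}$, of length $\pi-\theta$.

Thus the link is a simple bipartite graph. Its edges of length $\pi-\theta$ form two disjoint stars, and each edge of length $\theta$ joins one star to the other. So an embedded cycle has at least four edges, of which a positive even number have length $\theta$. Its length is at least $\min\{2\theta+2(\pi-\theta),\,4\theta\}=2\pi$.

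\smallskip\noindent\emph{Step 4: the link at a vertex $p$ of $\widetilde X$.}
Let $L$ be the link of $p$ in $\widetilde X$, with metric $d$. The new link $L^+$ is obtained from $L$ in two stages. First, at each direction $x\in L$ taken by a line we attach a \emph{stem} of length $\eta$. Second, for each turn $\{x,y\}$ taken by a line we join the tips of the two stems by a single \emph{arc}. This arc has length $\pi-2\eta-\delta$ if the turn is strict, and $\pi-2\eta$ otherwise.

The space $L^+$ is locally CAT(1). As $L$ is CAT(1), it suffices to consider an embedded circle in $L^+$ that contains some number $k\ge1$ of arcs.
\begin{itemize}
\item If $k\ge3$, its length exceeds $3(\pi-3\eta)>2\pi$.
\item If $k=2$, the two arcs belong to different turns. So the circle also contains a path in $L$ between two distinct edge directions, and its length exceeds $2(\pi-3\eta)+\mu>2\pi$.
\item If $k=1$, it consists of the arc of a turn $\{x,y\}$, both stems, and a path in $L$ from $x$ to $y$. Its length is at least $(\pi-\delta)+(\pi+\mu)$ if the turn is strict, and at least $\pi+\pi$ otherwise.
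\end{itemize}
Hence $L^+$ is CAT(1), and $X^+$ is non-positively curved.

Finally, let $x',y'\in L$ satisfy $d(x',y')=\pi$. Suppose that they are joined in $L^+$ by an embedded path of length less than $\pi$. This path contains exactly one arc, together with its stems. The corresponding turn $\{x,y\}$ must be strict, and can be labelled so that $d(x',x)+d(y,y')<\delta$. Then $d(x,y)<\pi+\delta$, contrary to the choice of $\mu$. So $x'$ and $y'$ remain at distance $\pi$. At a point of $\widetilde X$ that is not a vertex, the link gains at most one arc, of length $\pi$. This proves (c).
\end{proof}

The next lemma takes us back to complexes, and creates new strict turns in the process.

\begin{lemma}\label{lem:flatten}
Let $Z$ be a non-positively curved collared complex. Let $\mathcal L$ be a finite family of compact local geodesics in $Z$ that includes the rims, and let $P$ be a finite set of points of the collars at which the curvature is negative. Then the metric can be changed inside the collars so that
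\begin{itemize}
\item $Z$ becomes a non-positively curved complex;
\item the members of $\mathcal L$ remain local geodesics, with the same parametrization by arc length;
\item at each point of $P$, the angle of every sector of the collar bounded by members of $\mathcal L$ increases strictly.
\end{itemize}
\end{lemma}

\begin{proof}
Triangulate the collars by small non-degenerate geodesic triangles, so that the points of $P$ are vertices and the members of $\mathcal L$ meet the collars only in the $1$-skeleton. Replace each triangle by its Euclidean comparison triangle. No angle decreases. Since $Z$ is a surface near the collars, the only effect on links is to lengthen some circles and arcs, which gives the first two claims. By the Flat Triangle Lemma \cite[Proposition~II.2.9]{BH}, every angle at a point of $P$ increases strictly.
\end{proof}

\section{Compatible Euclidean metrics imply CAT(0)}\label{sec:suff}
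\begin{thm}\label{thm:tower}
If the system \eqref{eq:system} of a tower has a solution, then $X_m$ is homotopy equivalent to a non-positively curved complex of dimension at most~$3$.
\end{thm}

Fix a solution as at the end of Remark~\ref{rem:forms}, and set
\[\tau_v=\sqrt{h_v(t_v)},\qquad D=\max_v\tau_v.\]
We prove the following statement by induction on $j$. The theorem is the case $j=m$, $S=\emptyset$.

\medskip
\noindent$(\mathrm P_j)$ \emph{Let $S$ be a finite set of free homotopy classes of transverse loops in $X_j$, on each of which $\chi=1$. Then $X_j$ is homotopy equivalent to a non-positively curved complex of dimension at most $3$, in which every fibre $t_v$ is represented by a plain closed geodesic of length $\tau_v$, and every member of $S$ is represented by a strict closed geodesic of length greater than $D$.}
\medskip

\begin{lemma}
The statement $(\mathrm P_0)$ holds.
\end{lemma}

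\begin{proof}
For each flat $A$, let $T_A$ be the torus $(A\otimes\R)/A$ with the Euclidean metric from Remark~\ref{rem:forms}. For an edge $e$ joining $A$ to $v$, let $\ell_e>0$ be the length of the component of $r_A$ orthogonal to $t_v$.

If $F_v$ is trivial, let $Y_v$ be an interval. Otherwise, take a metric rose with fundamental group $F_v$, so large that the geodesic representing $r_e$ is longer than $\ell_e$ for each edge $e$ at $v$. By (B3) and (B4), Proposition~\ref{prop:funnel} applies. It gives a collared complex $Y_v$ in which each $r_e$ is represented by a rim of length $\ell_e$, and all collars have width greater than $D$.

Let $B_v$ act on $\widetilde Y_v\times\R$, on the first factor through the projection to $F_v$ and on the second by the translations $h_v/\tau_v$. This action is free, proper and cocompact; let $M_v$ be the quotient. By Remark~\ref{rem:forms}, the torus in $M_v$ lying over the rim of $r_e$ is isometric to $T_A$, by an isometry inducing the edge monomorphism. Use these isometries to glue all the $M_v$ to the tori $T_A$. The tori are embedded and locally convex, so the resulting space $M$ is non-positively curved \cite[Proposition~II.11.6]{BH}. It is homotopy equivalent to $X_0$.

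Represent a member of $S$ by a closed geodesic $\gamma$ in $M$. At a point of $T_A$, the space of directions is a union of hemispheres with a common equator $C$, one for each edge at $A$. A geodesic tangent to $T_A$ stays in $T_A$. Since $\gamma$ is transverse, it is not contained in a torus, and it is not disjoint from all of them. So it meets some $T_A$ at a point $p$ where its two directions $\xi,\xi'$ lie in open hemispheres.

These hemispheres are distinct, because $d(\xi,\xi')\ge\pi$. Let $e\ne e'$ be the corresponding edges, leading to blocks $v$ and $v'$. The projections of $\gamma$ to $Y_v$ and $Y_{v'}$ leave the rims transversally. In particular, $|\gamma|>D$.

Now apply Lemma~\ref{lem:flatten} to every $Y_v$. The family $\mathcal L$ consists of the rims and the projections of the arcs in which the geodesics $\gamma$ cross $M_v$, and $P$ consists of the endpoints of these projections. Rebuild $M$ from the new spaces $Y_v$. The tori are unchanged, and we get a non-positively curved complex of dimension at most $3$. Each $\gamma$ keeps its length, and none of its angles decreases.

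We claim that the turn of $\gamma$ at $p$ is now strict. The hemisphere containing $\xi$ has become the spherical suspension of an arc of length greater than $\pi$, with poles $\pm t_v\in C$. For $\zeta\in C$ we have
\[\cos d(\xi,\zeta)=\cos a\cos b+\sin a\sin b\cos(\min\{\phi,\pi\}).\]
Here $a\in(0,\pi)$ and $b\in[0,\pi]$ are the distances from $\xi$ and $\zeta$ to the pole $t_v$, and $\phi$ is the angle in $Y_v$ between their projections. The numbers $a$ and $b$ have not changed. The angle $\phi$ was in $(0,\pi)$ and has strictly increased. Hence $d(\xi,\zeta)$ has strictly increased, unless $\zeta=\pm t_v$, in which case it is unchanged. The same holds for $\xi'$ and $\pm t_{v'}$.

The two pairs of poles are disjoint, since $k_e\ne k_{e'}$. Therefore
\[d(\xi,\zeta)+d(\zeta,\xi')>\pi\quad\text{for all }\zeta\in C.\]
The compact circle $C$ separates $\xi$ from $\xi'$ and is isometrically embedded in each suspension. So $d(\xi,\xi')>\pi$, as claimed.

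Finally, the circle in $M_v$ over a point of $Y_v$ away from the rims is a plain closed geodesic of length $\tau_v$ representing $t_v$.
\end{proof}

\begin{lemma}
For $1\le j\le m$, the statement $(\mathrm P_{j-1})$ implies $(\mathrm P_j)$.
\end{lemma}

\begin{proof}
Let $S_0$ consist of the members of $S$ that can be homotoped into $X_{j-1}$, and choose a representative in $X_{j-1}$ for each of them. These loops are transverse in $X_{j-1}$ and pairwise non-homotopic. None of them is homotopic to $g_j$, because $g_j$ is homotopic to a fibre in $X_j$. Since $\chi=1$ on $S_0\cup\{g_j\}$, no member of this set is a proper power or is homotopic to the inverse of another.

Apply $(\mathrm P_{j-1})$ to $S_0\cup\{g_j\}$, and then apply Proposition~\ref{prop:funnel} to the resulting strict geodesics. For $g_j$ we prescribe the rim length $\tau_{v_j}$, which is at most $D$. For the members of $S_0$ we prescribe any admissible rim lengths greater than $D$. The fibres are still represented by plain closed geodesics of the same lengths.

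Join the rim of $g_j$ to the geodesic representing $t_{v_j}$ by a flat cylinder. This produces a collared complex $Z$ homotopy equivalent to $X_j$, which is non-positively curved by \cite[Proposition~II.11.13]{BH}. The cylinder only adds arcs of length $\pi$ to links, so the fibres remain plain.

Represent each member of $S\setminus S_0$ by a closed geodesic $\gamma$ in $Z$. As $\gamma$ cannot be homotoped off the cylinder, it crosses the cylinder from one end to the other. So it enters the collar of $g_j$ transversally through the rim. Thus $|\gamma|>D$, and $\gamma$ passes through an interior point of the collar where the curvature is negative.

Apply Lemma~\ref{lem:flatten} to these geodesics and the rims, with $P$ containing one such point on each $\gamma$ and a point on each rim. At its chosen point, $\gamma$ now makes an angle greater than $\pi$ on both sides, so it is strict. The members of $S_0$ are represented by rims that are free boundary circles, and these become strict as well. The fibres are disjoint from the collars and are not affected.
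\end{proof}

This completes the proof of Theorem~\ref{thm:tower}.

\section{CAT(0) free-by-cyclic groups}
We can now establish the statements from the Introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proper cocompact actions are semisimple, so (i) implies (ii). The abelian subgroups of $G$ are free abelian of rank at most $2$, so (ii) implies (iii) by Lemma~\ref{lem:lengths}.

Given a Euclidean structure $Q$ and any tower for $G$, set
\[q_A(k)=Q(r_A^ks_A),\qquad h_v(x)=\tfrac12\bigl(Q(xt_v)-Q(x)-Q(t_v)\bigr).\]
The edge monomorphisms are induced by conjugations in $G$, so (E1)--(E3) show that this solves \eqref{eq:system}. Thus (iii) implies (iv) for every tower, and towers exist by Proposition~\ref{prop:tower}.

If the system of some tower for $G$ has a solution, then a finite index subgroup of $G$ is CAT(0), by Theorem~\ref{thm:tower}. Theorems~\ref{thm:hier} and~\ref{thm:core} now give (i). So (i)--(iv) are equivalent.

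Condition (ii) passes to subgroups, and hence it implies (v) by what we have just proved. Conversely, assume (v) and take the tower from Proposition~\ref{prop:tower}. Let $H$ be the fundamental group of a component of $X_0$. Since $\chi$ maps every block and flat onto $\Z$, the free group $H\cap F$ splits over the same finite graph, with vertex groups $F_v$ and $\langle r_A\rangle$ and with cyclic edge groups. The fibres centralize their blocks, and the fibres at a flat $A$ differ by powers of $r_A$. So the monodromy of $H$ is a product of Dehn twists in the edges of this splitting, and it grows at most linearly.

Therefore $H$ is CAT(0), and Lemma~\ref{lem:lengths} solves the part of \eqref{eq:system} that belongs to this component. Different components involve different unknowns, so (iv) holds.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:apps}]
Claim (a) follows from Theorems~\ref{thm:hier} and~\ref{thm:core}. So does (b), because $\mathfrak H$ is closed under passing to finitely generated subgroups. Indeed, such a subgroup acts cocompactly on a subtree of the Bass--Serre tree, with finitely generated virtually abelian edge stabilizers. Its vertex stabilizers are then finitely generated, and induction applies.

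For (c), take a tower for $G$. By \cite[Propositions~3.9 and~8.1]{MM}, given finitely many finitely generated abelian subgroups of a group with (VRC), there is an isometric action of the group on a Euclidean space in which each of them acts properly. Apply this to the flats and to the subgroups $\langle t_v\rangle$. Euclidean isometries are semisimple, so Lemma~\ref{lem:lengths} and Remark~\ref{rem:forms} give a solution of \eqref{eq:system}. Hence $G$ is CAT(0), by Theorem~\ref{thm:main}.
\end{proof}

In the examples below, $t$ denotes the stable letter, with $txt^{-1}=\varphi(x)$.

\begin{ex}\label{ex:base}
Let $H$ be the mapping torus of $a\mapsto a$, $b\mapsto ba$, and put $a'=bab^{-1}$. It is given by a block system with one block $B=\langle a,a'\rangle\times\langle t\rangle$ and one flat $\langle a,t\rangle$. They are joined by two edges, with $(k_e,r_e)=(0,a)$ and $(1,a')$. The system \eqref{eq:system} says that $q(0)=q(1)=h(t)$ and
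\begin{equation}\label{eq:h}
h(a)=-\alpha/2,\qquad h(a')=\alpha/2,\qquad\alpha>0,
\end{equation}
so it is solvable.

The group in Example~\ref{ex:high} is obtained from $H$ by successively adding the relations $x_i^{-1}tx_i=w_it$, for $i\ge3$. The exponent sum in $x_{i-1}$ is a homomorphism on $\langle x_1,\dots,x_{i-1},t\rangle$ that vanishes on $B$ but not on $w_it$. Hence these relations define a tower over the block space of $H$, and the group is CAT(0).
\end{ex}

\begin{ex}
Let $G_w$ be the mapping torus of $a\mapsto a$, $b\mapsto ba$, $c\mapsto cw$, where $w\in\langle a,b\rangle$. Define $\sigma\colon\langle a,a'\rangle\to\Z$ by $\sigma(a)=1$ and $\sigma(a')=-1$. The proof of Lemma~\ref{lem:add} leads to three cases.
\begin{itemize}
\item If $wt$ is not conjugate into $B$ in $H$, then the system is that of Example~\ref{ex:base}, and $G_w$ is CAT(0).
\item If $wt$ is conjugate in $H$ to $a^kt$, then the only new constraint is $q(k)=q(0)$. So $G_w$ is CAT(0) if and only if $k\in\{0,1\}$. The case $k=2$ is Gersten's example \eqref{eq:Gersten}.
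\item Otherwise $wt$ is conjugate to $r^nt$, where $n\ge1$ and $r\in\langle a,a'\rangle$ gives rise to a new flat $A$. The new constraints are $q_A(0)=q_A(n)=h(t)$ and $h(r)=-n\alpha_A/2<0$. By \eqref{eq:h}, $G_w$ is CAT(0) if and only if $\sigma(r)>0$. For $w=[a,a']$ this recovers a non-example from \cite{Del}.
\end{itemize}
\end{ex}

Our construction does not cover automorphisms of exponential growth. A Euclidean structure is still necessary for their mapping tori to be CAT(0), by Lemma~\ref{lem:lengths}.

\begin{question}
Is every free-by-cyclic group with a Euclidean structure CAT(0)?
\end{question}

\end{document}
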